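\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gexp}{\mathcal{G}_{\mathrm{exp}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Generic growth of energy for time-periodic wave equations]{Generic exponential growth of energy for time-periodic wave equations in two and three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
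We study the wave and Klein--Gordon equations in two time-periodic settings: inside a strictly null-convex cavity with a moving wall, and for a Lorentzian metric on $\R\times N$, where $N$ is a closed manifold with positive first Betti number, such as a torus. In two and three space dimensions, we prove that solutions with exponentially growing energy exist for a $C^\infty$-open and dense set of walls, respectively of metrics. No smallness or symmetry is assumed. In every dimension, an open and dense set of systems has solutions whose energy tends to infinity. The proof attaches a rotation number to the extremal light rays. Either this number varies along a monotone deformation, and then some ray closes up, or it is locked at a rational value, and then the rays ruling a periodic wave front are blueshifted. As an application, null geodesic incompleteness is $C^\infty$-generic in an open class of Lorentzian metrics on closed manifolds of dimension three and four.
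\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a scalar wave confined by a perfectly reflecting wall,
\begin{equation}\label{eq:cav}
\partial_t^2\psi-\Delta\psi+\mathtt m\psi=0\quad\text{in } Q:=\bigcup_{t\in\R}\{t\}\times\Omega_t,\qquad \psi=0\quad\text{on }\Sigma:=\partial Q,
\end{equation}
where $\mathtt m\ge0$ and the bounded domains $\Omega_t\subset\R^d$ satisfy $\Omega_{t+1}=\Omega_t$. Consider also its counterpart without boundary,
\begin{equation}\label{eq:met}
(\square_g-\mathtt m)\psi=0\quad\text{on }\R\times N,
\end{equation}
where $N$ is a closed manifold of dimension $d$ and the Lorentzian metric $g$ is $1$-periodic in $t$. In both cases the energy\footnote{Solutions are complex valued. On $N$, the norm and the integral refer to any fixed Riemannian metric.}
\[
\En(t):=\int\big(|\partial_t\psi|^2+|\nabla\psi|^2+\mathtt m|\psi|^2\big)(t,x)\,dx
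\]
need not be conserved, and it grows at most exponentially. Exponential growth is called \emph{parametric resonance}. For \eqref{eq:cav}, it is the classical mechanism behind resonant photon production in the dynamical Casimir effect \cite{Dod}. The problem addressed here is whether parametric resonance is \emph{typical}.

For $d=1$ and $\mathtt m=0$ this is well understood, because the light rays define a diffeomorphism of the circle. The works of Cooper \cite{Coo}, Cooper--Koch \cite{CK}, Dittrich--Duclos--Gonzalez \cite{DDG} and de la Llave--Petrov \cite{LP} show that its hyperbolic periodic orbits produce exponential growth, while a Diophantine rotation number keeps the energy bounded. For typical motions, the resonant parameters fill a dense union of intervals, whose complement has positive measure. For one-dimensional media, see \cite{DH} on growth and \cite{BFPT} on stability.

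For $d\ge2$ there is no such circle map, and this case is explicitly left aside in \cite{LP}. The closest result is due to Popov--Rangelov \cite{PR}, who showed, outside a moving obstacle, that a trapped ray with exponentially increasing frequency forces exponential growth of the local energy. Colombini--Rauch \cite{CR} constructed time-periodic metrics with exponentially growing solutions. There are also perturbative computations for separable cavities driven at resonance, such as \cite{CDM}. For Schr\"odinger equations, generic growth of Sobolev norms is known for small resonant perturbations of the harmonic oscillator \cite{Mas}. These results concern particular systems or their neighbourhoods. To our knowledge, it was not known in any dimension $d\ge2$ whether an open set of walls or of metrics could have only solutions of bounded energy. The difficulty is that one starts from a ray dynamics about which nothing is known, and for which no $C^\infty$ closing lemma is available.

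\subsection{Admissible systems and the main theorems}
Throughout, $d\ge2$. A \emph{cavity} is a smooth map $X:\R\times\mathbb S^{d-1}\to\R^d$ such that
\[
X(t+1,y)=X(t,y),\qquad |\partial_tX|<1,
\]
and each $X(t,\cdot)$ is an embedding, with image $\partial\Omega_t$. Write $Q=\{\Theta<0\}$, where $\Theta$ is smooth and $d\Theta\neq0$ on $\Sigma=\{\Theta=0\}$. The cavity is \emph{strictly null-convex} if
\[
\nabla^2\Theta(\ell,\ell)>0\quad\text{for every null vector }\ell\neq0\text{ tangent to }\Sigma .
\]
We denote by $\mathcal C$ the set of strictly null-convex cavities, with the $C^\infty$ topology. These conditions are $C^2$-open. They hold near every static body with positively curved boundary. They also hold, after rescaling the period to $1$, for every periodic family of such bodies traversed slowly enough, whatever its amplitude. A ball of radius $R(t)$ belongs to $\mathcal C$ exactly when $|R'|<1$ and $(R^2)''<2$.

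\begin{theorem}[Vibrating cavities]\label{th:cav}
Let $d\in\{2,3\}$. There is an open and dense subset of $\mathcal C$ such that, for each cavity in it, the following holds for some $\chi>0$.
\begin{itemize}[leftmargin=6mm]
\item There is a light ray whose frequency is at least $e^{\chi t}$ for all large $t$.
\item For every $\mathtt m\ge0$, there is a dense set of data in $H^1_0(\Omega_0)\times L^2(\Omega_0)$ for which the solution of \eqref{eq:cav} satisfies $\En(t)\ge e^{\chi t}$ for all large $t$.
\end{itemize}
\end{theorem}

Next, let $N$ be a closed connected manifold of dimension $d$ with $b_1(N)>0$. We denote by $\mathcal M$ the set of smooth Lorentzian metrics on $(\R/\Z)\times N$ for which $\partial_t$ is timelike and the slices $\{t\}\times N$ are spacelike, with the $C^\infty$ topology. They are the metrics
\begin{equation}\label{eq:adm}
g=-\alpha^2dt^2+h(dx-\beta\,dt,\,dx-\beta\,dt),\qquad |\beta|_h<\alpha,
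\end{equation}
where the lapse $\alpha$, the shift $\beta$ and the Riemannian metric $h$ depend on $(t,x)$.

\begin{theorem}[Time-periodic metrics]\label{th:met}
Let $d\in\{2,3\}$. For every metric in an open and dense subset of $\mathcal M$, both conclusions of Theorem \ref{th:cav} hold for \eqref{eq:met}, with data in $H^1(N)\times L^2(N)$. Any $g\in\mathcal M$ can be approximated by metrics of this subset which differ from $g$ only in the lapse.
\end{theorem}

In higher dimensions we obtain generic instability with a weaker rate.

\begin{theorem}[All dimensions]\label{th:all}
Let $d\ge2$. For every system in an open and dense subset of $\mathcal C$, respectively of $\mathcal M$, and every $\mathtt m\ge0$, one has $\En(t)\to\infty$ as $t\to+\infty$ for a dense set of data, and $\limsup_{t\to+\infty}\En(t)/t=\infty$ for a residual set of data.
\end{theorem}

\begin{remark}
In particular, in every dimension, the systems for which all solutions have bounded energy form a nowhere dense set. No stability theorem in the energy space can therefore hold on an open subset of $\mathcal C$ or $\mathcal M$, however far from the static systems.
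\end{remark}

\begin{remark}
Genericity is meant in the topological sense. Already for $d=1$, one cannot replace it by full measure in parameters. The growing solutions have finite energy, and we do not claim that they are smooth. We do not treat cavities which fail to be null-convex, or manifolds with $b_1=0$. The assumption $d\le3$ enters in a single inequality, \eqref{eq:ball}, and we do not know whether the exponential rate is generic for $d\ge4$.
\end{remark}

\subsection{Applications to periodic media and to geodesic completeness}
Theorem \ref{th:met} covers the standard model of a medium modulated in space and time.

\begin{cor}\label{cor:torus}
Let $d\in\{2,3\}$. For an open and dense set of positive functions $c\in C^\infty(\T^{1+d})$, the equation $\partial_t^2\psi=\operatorname{div}(c(t,x)^2\nabla\psi)$ on $\R\times\T^d$ has solutions with exponentially growing energy.
\end{cor}

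Carri\`ere--Rozoy \cite{CaR} used circle diffeomorphisms to show that a generic Lorentzian $2$-torus is geodesically incomplete. The next statement is an analogue in dimensions three and four.

\begin{cor}\label{cor:inc}
Let $d\in\{2,3\}$. The null geodesically incomplete metrics on $(\R/\Z)\times N$ contain a $C^\infty$-open and dense subset of $\mathcal M$.
\end{cor}

\subsection{Comments on the proof}
We keep track only of extremal rays: those which take the longest time to make $n$ reflections in a cavity, and those which take the shortest time to wind $n$ times around $N$. Along a fixed spatial path, the arrival time of light is the lift of a circle homeomorphism, as in $1+1$ dimensions. Optimizing over paths preserves monotonicity, and this defines a rotation number $\rho$. We then change the speed of light relative to the driving frequency. If $\rho$ varies, some extremal ray becomes periodic, and a further perturbation makes it stably blueshifted. If $\rho$ does not vary, we show that it is rational and construct periodic wave fronts. These need not contain periodic rays. However, they move monotonically with the parameter, hence at finite speed in $L^1$ for almost every value. When the fronts have dimension at most two, this forces an exponential blueshift.

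Several ingredients have a history. Maximal polygons go back to Birkhoff \cite{Bir}. Closing an orbit by moving an action value monotonically is familiar for circle maps and underlies Irie's closing lemma \cite{Iri}. The special role of integer action values for contact maps appears in \cite{San}. Our fronts are discrete weak KAM solutions \cite{Fat} of contact type \cite{WWY}; see \cite{Suh} for Lorentzian Aubry--Mather theory, and \cite{RWY} for the link between the stability of such solutions and averages over Mather measures. The use of almost everywhere differentiability in a parameter is Struwe's monotonicity trick \cite{Str}. The main new step is the proof of a positive exponent, on an open set of systems, in the locked case.

\subsection{Overview of the paper}
Section \ref{se:pre} reduces the theorems to statements about light rays. Section \ref{se:abs} contains the main argument, in a form which covers both settings. Sections \ref{se:cav} and \ref{se:met} verify its hypotheses, and perturb periodic rays, for cavities and for metrics respectively. The proofs are completed in Section \ref{se:end}.

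\section{Preliminaries}\label{se:pre}

A \emph{system} is an element of $\mathcal C$ or of $\mathcal M$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Light rays}
A light ray is a curve $t\mapsto x(t)$ together with a null covector $\zeta=\xi\cdot dx-E\,dt$ along it, subject to the rules below. The number $E>0$ is its \emph{frequency}.

For the metric \eqref{eq:adm}, the pair $(x,\xi)$ solves Hamilton's equations for
\[
H(t,x,\xi)=\beta\cdot\xi+\alpha|\xi|_h ,
\]
and $E=H$, which is comparable to $|\xi|_h$. Equivalently, $(t,x(t))$ is a null geodesic and $\zeta$ is dual to its velocity in an affine parametrization.

In a cavity, a light ray is a broken line with locally finitely many vertices. These lie on $\Sigma$, and the segments are transversal to $\Sigma$ there. Each open segment lies in $Q$, and on it $\xi$ is constant, $E=|\xi|$ and $\dot x=\xi/E$. At a vertex, the covectors $\zeta^-$ and $\zeta^+$ before and after the reflection agree on $T\Sigma$. Thus $\zeta^--\zeta^+$ is a multiple of the spacelike covector $d\Theta$. Taking the Minkowski product with $d\Theta$ shows that the multiple is positive, so that
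\begin{equation}\label{eq:jump}
\xi^--\xi^+=b\,\nu,\qquad b>0,
\end{equation}
where $\nu$ is the outer unit normal to $\Omega_t$. We take $E(t)$ to be right-continuous.

A ray is \emph{periodic with multiplier $\kappa>0$} if $x(t+j)=x(t)$ and $\xi(t+j)=\kappa\,\xi(t)$ for some integer $j\ge1$. We set
\[
K_n:=\sup E(n)/E(0),
\]
the supremum being over all rays defined on a neighbourhood of $[0,n]$. The open sets in our theorems are the following.
\begin{itemize}[leftmargin=6mm]
\item $\Gexp$ is the interior of the set of systems which have a ray, defined on $\R$, such that $\liminf_{t\to+\infty}t^{-1}\log E(t)>0$.
\item $\mathcal G\supset\Gexp$ is the interior of the set of systems for which $\sum_n1/K_n<\infty$.
\end{itemize}

\subsection{From rays to waves}
Let $\mathcal H$ be the space of data at $t=0$, that is $H^1_0(\Omega_0)\times L^2(\Omega_0)$ or $H^1(N)\times L^2(N)$. Both equations are well posed in $\mathcal H$; see \cite{CS} for moving walls. By the energy estimate and periodicity,
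\begin{equation}\label{eq:energy}
\En(t)\le C\,\En(s)\qquad\text{for }|t-s|\le1,
\end{equation}
and the same holds for the $H^1\times L^2$ norm.

We use the Gaussian beam construction of Ralston \cite{Ral}, which allows transversal reflections; see also \cite{Sbi}. It gives the following. Take a ray on $[s,s']$ with no reflection at $s$ or $s'$. Then there are exact solutions $\psi_\hbar$, $0<\hbar\le1$, whose Cauchy data at the times $s$ and $s'$ agree, up to $O(\hbar^2)$ in $H^1\times L^2$, with those of
\begin{equation}\label{eq:beam}
\hbar^{1-d/4}A_\hbar\, e^{i\varphi/\hbar}.
\end{equation}
Here $A_\hbar$ is a polynomial in $\hbar$ with smooth coefficients supported near the ray, and $A_0\neq0$ on the ray. The phase is real on the ray, with $d\varphi=\zeta$ there, and $\operatorname{Im}\varphi$ is comparable to $\dist(x,x(t))^2$.

The next statement is a variant of the principle of Popov--Rangelov \cite{PR}. Its last step is a simple case of the results on orbits of operators in \cite{MV}.

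\begin{prop}\label{pr:wave}
Fix a system and $\mathtt m\ge0$. Define $U_n:\mathcal H\to L^2$ by $U_nf=(\partial_t\psi,\nabla\psi,\sqrt{\mathtt m}\,\psi)(n)$, where $\psi$ has data $f$. Then $\|U_n\|^2\ge cK_n$. Moreover, for every summable sequence $\gamma_n>0$, there is a dense set of data such that
\[
\En(t)\ge\gamma_nK_n\qquad\text{for all large $n$ and all }t\in[n,n+1].
\]
\end{prop}

\begin{proof}
Take a ray defined near $[0,n]$. Choose $s\in(0,1)$ so small that the ray is defined up to time $s':=n+s$ and has no reflection in $(0,s]\cup(n,s']$. The charge $\operatorname{Im}\int\psi\,\overline{\mathbf n\psi}$, where $\mathbf n$ is the future unit normal to the slices and the measure is the induced one, is conserved. In a cavity, this is because its flux through $\Sigma$ vanishes by the Dirichlet condition. By \eqref{eq:beam}, at each of the times $s,s'$ and for small $\hbar$, the quotient of the energy of $\psi_\hbar$ by its charge is comparable to $E/\hbar$, with constants depending only on the system. Hence $\En(s')/\En(s)\ge cE(n)/E(0)$.

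At time $s$, the data of $\psi_\hbar$ tend weakly to zero, and their squared norm is comparable to their energy, which stays away from zero. We use \eqref{eq:energy} to return to the times $0$ and $n$. This shows that $K_n<\infty$ and that
\begin{equation}\label{eq:ess}
\text{each closed subspace of finite codimension contains a unit vector $f$ with }\|U_nf\|^2\ge cK_n .
\end{equation}

Let $f_0\in\mathcal H$ and $n_0\ge1$. For $n\ge n_0$, choose inductively a unit vector $f_n$ as in \eqref{eq:ess} which is orthogonal to $f_k$, $U_n^*U_nf_k$ and $U_k^*U_kf_k$ for all earlier indices $k$, including $k=0$. Then $U_nf_n\perp U_nf_k$ whenever $n\ge n_0$ and $k\ne n$. Therefore $f=f_0+\sum_{n\ge n_0}(L\gamma_n)^{1/2}f_n$ satisfies $\|U_nf\|^2\ge cL\gamma_nK_n$ for $n\ge n_0$. We fix $L$ large, apply \eqref{eq:energy}, and note that $f\to f_0$ as $n_0\to\infty$.
\end{proof}

\section{Extremal chains and their rotation number}\label{se:abs}

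\subsection{Setting and statements}
Let $Y$ be a closed Riemannian manifold of dimension $d-1$, not necessarily connected. Suppose that to each system $Z$ is attached a function $F_Z(t,y,y')$ on $\R\times Y\times Y$.

A \emph{chain} of $Z$ is a finite or infinite sequence $w_k=(t_k,y_k)$ with $t_{k+1}=F_Z(t_k,y_k,y_{k+1})$. The triples $(t_k,y_k,y_{k+1})$ are its \emph{steps}. A chain with at least two steps is \emph{optimal} if each interior $y_k$ maximizes
\[
y\longmapsto F_Z\big(F_Z(t_{k-1},y_{k-1},y),\,y,\,y_{k+1}\big).
\]

Fix a system $X$. We assume that there are a neighbourhood $\mathcal N$ of $X$, an open set $W\subset\R\times Y^2$ invariant under integer translations of $t$, and a continuous path $X_\lambda\in\mathcal N$, $0\le\lambda\le\lambda_0$, with $X_0=X$, such that the following holds with constants uniform in $Z\in\mathcal N$. We write $F_\lambda$ for $F_{X_\lambda}$.
\begin{itemize}[leftmargin=11mm]
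\item[(A1)] $F_Z$ is Lipschitz and strictly increasing in $t$. The function $F_Z-t$ is bounded, $1$-periodic in $t$, and depends continuously on $Z$ in the uniform norm.
\item[(A2)] $W$ contains all steps of all optimal chains of $X$. On $W$, the function $F_Z$ is smooth, its first and second derivatives are bounded, and $\partial_tF_Z\ge c$.
\item[(A3)] $F_\lambda$ is smooth on $[0,\lambda_0]\times W$, and $\partial_\lambda F_\lambda\ge c$ there. If $\lambda'<\lambda<\lambda''$, then $F_{\lambda'}\le F_Z\le F_{\lambda''}$ everywhere, for all $Z$ close enough to $X_\lambda$.
\end{itemize}
These properties survive when $\mathcal N$ and $\lambda_0$ are made smaller. If $Z_i\to X$, any limit of optimal two-step chains of the $Z_i$ is an optimal chain of $X$. By compactness, we may thus assume that
\begin{equation}\label{eq:inside}
\text{all steps of optimal chains of all $Z\in\mathcal N$ are at distance $\ge c$ from the complement of }W.
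\end{equation}

Consider a chain near whose steps $F=F_Z$ is smooth, and let a superscript $k$ denote evaluation at the $k$-th step. The \emph{gains} $\mu_k$ are defined by
\[
\mu_0=1,\qquad \mu_{k+1}=\mu_k/\partial_tF^k .
\]
They will be comparable to the frequencies of a light ray. An optimal chain satisfies Fermat's equation at its interior points:
\begin{equation}\label{eq:fermat}
\partial_{y'}F^{k-1}=-\,\partial_yF^k/\partial_tF^k .
\end{equation}

A chain is \emph{periodic} if $w_{k+n}=w_k+(j,0)$ for some $n\ge2$ and $j\in\Z$. Its \emph{multiplier} is then $\mu_n$. Let $\mathcal F(t,y_0,\dots,y_n)$ be the final time of the chain through $y_0,\dots,y_n$ which starts at time $t$. By the chain rule, the periodic solutions of \eqref{eq:fermat} with multiplier $1/a$ correspond to the solutions, with $y_n=y_0$, of
\begin{equation}\label{eq:per}
\mathcal F-t=j,\qquad \partial_t\mathcal F=a,\qquad \partial_{y_0}\mathcal F+a\,\partial_{y_n}\mathcal F=0,\qquad \partial_{y_k}\mathcal F=0\quad(0<k<n).
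\end{equation}
We also set
\[
S(t,y_0,\dots,y_{n-1}):=\mathcal F(t,y_0,\dots,y_{n-1},y_0)-t,\qquad T_n(Z):=\max S .
\]
For $a=1$, the system \eqref{eq:per} reads $S=j$, $dS=0$.

\begin{prop}\label{pr:exp}
Let $d\le3$. There is $\lambda\in[0,\lambda_0]$ for which one of the following holds.
\begin{itemize}[leftmargin=9mm]
\item[(a)] $T_n(X_\lambda)$ is an integer for some $n\ge2$.
\item[(b)] $X_\lambda$ has a periodic optimal chain with multiplier larger than $1$.
\item[(c)] Every $Z$ near $X_\lambda$ has a bi-infinite optimal chain with $\liminf_{n\to+\infty}n^{-1}\log\mu_n>0$.
\end{itemize}
\end{prop}

\begin{prop}\label{pr:sum}
In any dimension, there is $\lambda\in[0,\lambda_0]$ for which either \textup{(a)} holds, or the following does, for some $\rho\in\R$.
\begin{itemize}[leftmargin=9mm]
\item[(d)] Every $Z$ near $X_\lambda$ has, for each $n\ge2$, an optimal chain of $n$ steps with $t_n-t_0=n\rho+O(1)$, and the final gains $D_n$ of these chains satisfy $\sum_n1/D_n<\infty$.
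\end{itemize}
\end{prop}

\subsection{Closed chains and the rotation number}

\begin{lemma}\label{le:closed}
\textup{(i)} If $T_n(Z)\in\Z$ for some $n\ge2$, any maximizer of $S$ extends to a periodic optimal chain with multiplier $1$.

\textup{(ii)} For almost every $\lambda$, the system $X_\lambda$ has no periodic optimal chain with multiplier $1$.
\end{lemma}

\begin{proof}
(i) Since $t_n-t_0$ is an integer, the maximizer extends to a periodic chain. Any $n$ consecutive steps of this chain again maximize $S$. As $F_Z$ is strictly increasing in $t$, the chain is optimal. Hence $S$ is smooth near the maximizer, and $\partial_tS=0$ gives $\mu_n=1$.

(ii) Fix $n$ and $j$. On the open set of $(\lambda,t,y_0,\dots,y_{n-1})$ for which all $n$ steps lie in $W$, the function $S$ is smooth and $\partial_\lambda S>0$. So $\{S=j\}$ is a smooth hypersurface. By \eqref{eq:inside} and \eqref{eq:per}, a periodic optimal chain with multiplier $1$ is a critical point of the restriction of $\lambda$ to one of these countably many hypersurfaces. We conclude by Sard's theorem.
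\end{proof}

For $u\in C(Y)$, define
\[
(\mathcal L_Zu)(y'):=\max_{y\in Y}F_Z(u(y),y,y').
\]
This operator is nondecreasing in $u$ and in $F_Z$, is Lipschitz for the uniform norm, and commutes with the addition of integers. Its images are uniformly Lipschitz functions. Let $M_n(Z)$ be the maximum of $t_n-t_0$ over all chains of $n$ steps.

\begin{lemma}\label{le:rot}
There is a number $\rho(Z)$ such that $n\rho(Z)\le M_n(Z)\le n\rho(Z)+C$ and $|T_n(Z)-M_n(Z)|\le C$ for all $n$.
\end{lemma}

\begin{proof}
The sequence $M_n$ is subadditive, so $M_n/n$ converges to its infimum $\rho$. Changing the last point $y_n$ of a chain changes $t_n$ by at most $C$, which gives the estimate on $T_n$. Translating a maximizing chain so that $t_0\in(-1,0]$, the same remark gives $\mathcal L_Z^n0\ge j:=\lfloor M_n-1-C\rfloor$. Then $\mathcal L_Z^{kn}0\ge kj$ for all $k\ge1$, and so $n\rho\ge j$.
\end{proof}

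The function $\lambda\mapsto\rho(X_\lambda)$ is nondecreasing. If it is not constant, then $T_n(X_{\lambda_0})-T_n(X_0)>1$ for large $n$. Since $T_n(X_\lambda)$ is continuous in $\lambda$, alternative (a) holds and both propositions are proved. For the rest of this section, we therefore assume that
\begin{equation}\label{eq:locked}
\rho(X_\lambda)=\rho\qquad\text{for all }\lambda\in[0,\lambda_0].
\end{equation}

\subsection{The locked case: periodic fronts}
Set $\lambda_1=\lambda_0/2$ and $\mathcal N'=\{Z\in\mathcal N: F_{\lambda_1}\le F_Z\le F_{\lambda_0}\}$.

\begin{lemma}\label{le:front}
There are integers $p$ and $q\ge1$ with $\rho=p/q$, and uniformly Lipschitz functions $u^Z_k$ on $Y$, for $k\in\Z$ and $Z\in\mathcal N'$, such that
\[
u^Z_{k+1}=\mathcal L_Zu_k^Z,\qquad u^Z_{k+q}=u^Z_k+p,\qquad |u_k^Z-k\rho|\le C .
\]
Moreover, $F_Z\le F_{Z'}$ implies $u^Z_k\le u^{Z'}_k$.
\end{lemma}

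\begin{proof}
Call a sequence $(t_k,y_k)$ \emph{admissible} if $t_{k+1}\le F_{\lambda_1}(t_k,y_k,y_{k+1})$ for all $k$. Call it a \emph{$(p,q)$-cycle} if in addition it has $q$ steps and ends at its starting point translated by the integer $p$.

For $n\ge2$, take a chain of $X_0$ with $t_n-t_0=M_n(X_0)\ge n\rho$. It is optimal, so by (A3) it is admissible with a margin $c\lambda_1$ at every step. Fix a sufficiently fine finite net $V\subset(\R/\Z)\times Y$, independent of $n$, and move each point of the chain to a nearest lift of a point of $V$. Since $F_{\lambda_1}$ is Lipschitz, the new sequence is still admissible.

Among any $|V|+1$ consecutive points of this sequence, two agree modulo integer translations. We remove the cycle between them and translate the remaining tail by an integer. Repeating this, we decompose the sequence into cycles with at most $|V|$ steps and a remainder with fewer than $|V|$ steps. Suppose that all $(p,q)$-cycles with $q\le|V|$ had $p<q\rho$. They would then satisfy $p\le q(\rho-\eta)$, for some $\eta>0$ depending only on $\rho$ and $|V|$. Summing, we would get $n\rho-C\le n(\rho-\eta)+C$, which is false for large $n$. Hence there is a $(p,q)$-cycle with $p\ge q\rho$. Let $(t_*,y_*)$ be its starting point.

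For $Z\in\mathcal N'$, set $v_1=F_Z(t_*,y_*,\cdot)$ and $v_{n+1}=\mathcal L_Zv_n$. Following the cycle gives $v_q(y_*)\ge t_*+p$. Hence $v_{q+1}\ge v_1+p$, and then $v_{n+q}\ge v_n+p$ for all $n\ge1$. On the other hand, $v_n\le t_*+M_n(X_{\lambda_0})\le n\rho+C$ by \eqref{eq:locked}. It follows that $p=q\rho$ and that the monotone limits
\[
u_k^Z:=\lim_{i\to\infty}\,(v_{k+iq}-ip)
\]
exist. The convergence is uniform because the $v_n$ are uniformly Lipschitz. The two identities and the monotonicity in $F_Z$ pass to the limit. The uniform bound follows by comparison with $X_{\lambda_1}$ and $X_{\lambda_0}$.
\end{proof}

We write $u_k^\lambda$ for $u_k^{X_\lambda}$. A chain of $Z$ is \emph{calibrated} if $t_k=u_k^Z(y_k)$ for all its indices. Since $u^Z_{k+1}=\mathcal L_Zu^Z_k$, every point $(u_k^Z(y),y)$ is the end of a calibrated chain which is infinite in the past. By a diagonal argument, bi-infinite calibrated chains exist. Calibrated chains are optimal, because
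\[
F_Z\big(F_Z(t_{k-1},y_{k-1},y),y,y_{k+1}\big)\le F_Z(u_k^Z(y),y,y_{k+1})\le u_{k+1}^Z(y_{k+1})=t_{k+1}.
\]

\subsection{Proof of Proposition \ref{pr:exp}}
The function
\[
I(\lambda):=\sum_{k=0}^{q-1}\int_Yu_k^\lambda
\]
is nondecreasing on $[\lambda_1,\lambda_0]$. By Lebesgue's theorem and Lemma \ref{le:closed}, we can fix $\lambda\in(\lambda_1,\lambda_0)$ such that $I$ is differentiable at $\lambda$ and $X_\lambda$ has no periodic optimal chain with multiplier $1$. For small $\delta>0$, the set
\[
\mathcal V_\delta:=\{Z\in\mathcal N:\ F_{\lambda-\delta}\le F_Z\le F_{\lambda+\delta}\}
\]
is a neighbourhood of $X_\lambda$, by (A3). For $Z\in\mathcal V_\delta$, put $\Delta_k:=u_k^{\lambda+2\delta}-u_k^Z$. Then
\begin{equation}\label{eq:L1}
0\le\Delta_k\le C,\qquad \Delta_{k+q}=\Delta_k,\qquad \int_Y\Delta_k\le I(\lambda+2\delta)-I(\lambda-\delta)\le C\delta .
\end{equation}
From now on, constants may depend on $\lambda$, but not on $\delta$, on $Z$ or on the chain.

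\begin{lemma}\label{le:gap}
Let $(t_k,y_k)_{k\in\Z}$ be a calibrated chain of $Z\in\mathcal V_\delta$, with $\delta$ small. Set $\eps_k:=\Delta_k(y_k)$ and $\bar\eps:=\limsup_{n\to\infty}n^{-1}\sum_{k=1}^n\eps_k$. Then $c\delta\le\eps_k\le C\sqrt\delta$. There are balls $B_k$ centred at $y_k$, of radius at most $C\delta^{1/4}$, such that
\begin{equation}\label{eq:ball}
\int_{B_k}\Delta_k\ge c\,\eps_k^{(d+1)/2}\ge c\,\eps_k^2 .
\end{equation}
Finally,
\begin{equation}\label{eq:lyap}
\liminf_{n\to\infty}\frac1n\log\mu_n\ge\frac{c\,\delta}{\bar\eps}-C\bar\eps .
\end{equation}
\end{lemma}

\begin{proof}
Take a calibrated chain of $X_{\lambda+2\delta}$, infinite in the past, which ends at $(u_k^{\lambda+2\delta}(y_k),y_k)$. Let $(t',y')$ be its previous point. Then $u_k^{\lambda+2\delta}\ge F_{\lambda+2\delta}(t',y',\cdot)$, with equality at $y_k$. Next, let $\tau(y)$ be the solution of $F_Z(\tau(y),y,y_{k+1})=t_{k+1}$. Since $F_Z(u_k^Z(y),y,y_{k+1})\le t_{k+1}$, we have $u_k^Z\le\tau$, with equality at $y_k$.

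By \eqref{eq:inside} and (A2), both comparison functions have bounded second derivatives on a ball of fixed radius around $y_k$. In normal coordinates $z$ centred at $y_k$, we thus have
\[
\Delta_k(z)\ge\eps_k+\ell(z)-C|z|^2
\]
for some linear form $\ell$. Let $B_k$ have radius $c\sqrt{\eps_k}$, with $c$ small. Then $\Delta_k\ge\eps_k/2$ on the part of $B_k$ where $\ell\ge0$, and $\Delta_k\ge0$ on the rest. As $\dim Y=d-1$, this gives the first inequality in \eqref{eq:ball}. The second holds because $d\le3$ and $\eps_k\le C$. With \eqref{eq:L1}, we obtain $\eps_k\le C\sqrt\delta$ and the bound on the radius.

For small $\delta$, the triples $(t_k+s,y_k,y_{k+1})$ with $0\le s\le\eps_k$ therefore lie in $W$. On $W$, we have $F_{\lambda+2\delta}\ge F_{\lambda+\delta}+c\delta\ge F_Z+c\delta$ and $|\partial_t\log\partial_tF_Z|\le C$. Hence
\[
\eps_{k+1}\ge F_{\lambda+2\delta}(t_k+\eps_k,y_k,y_{k+1})-F_Z(t_k,y_k,y_{k+1})\ge\frac{\mu_k}{\mu_{k+1}}\,\eps_k\,e^{-C\eps_k}+c\delta .
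\]
In particular $\eps_k\ge c\delta$ for every $k$. Using $\eps_{k+1}-c\delta\le\eps_{k+1}e^{-c\delta/\eps_{k+1}}$, we get
\[
\log\frac{\mu_{k+1}}{\mu_k}\ge\log\frac{\eps_k}{\eps_{k+1}}+\frac{c\delta}{\eps_{k+1}}-C\eps_k .
\]
We sum over $0\le k<n$. The first terms on the right telescope to a quantity bounded in $n$. The inequality between the harmonic and arithmetic means then gives \eqref{eq:lyap}.
\end{proof}

The bound $\bar\eps\le C\sqrt\delta$ just fails to make the right-hand side of \eqref{eq:lyap} positive. We gain the missing constant by distinguishing two cases.

\smallskip\noindent\emph{Case 1: $X_\lambda$ has a periodic calibrated chain.}
We apply Lemma \ref{le:gap} to it, with $Z=X_\lambda$. The right-hand side of \eqref{eq:lyap} is at least $-C\sqrt\delta$. Letting $\delta\to0$ shows that the multiplier is at least $1$. By the choice of $\lambda$, it is not equal to $1$. Thus (b) holds.

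\smallskip\noindent\emph{Case 2: $X_\lambda$ has no periodic calibrated chain.}
Fix an integer $P\ge1$. We claim that there is $\eta>0$ such that, for all small $\delta$, every bi-infinite calibrated chain of every $Z\in\mathcal V_\delta$ satisfies
\begin{equation}\label{eq:sep}
\dist(y_k,y_{k+iq})\ge\eta\qquad\text{for all }k\in\Z,\ 1\le i\le P .
\end{equation}
Suppose not. Then there are $\delta_l\to0$, systems $Z_l\in\mathcal V_{\delta_l}$ and calibrated chains for which one of these distances tends to zero. After shifting indices by multiples of $q$ and passing to a subsequence, we may assume that $k$ and $i$ are fixed. We have $F_{Z_l}\to F_\lambda$ uniformly. For each index $n$, we also have $u_n^{Z_l}\to u_n^\lambda$ in $L^1$, by monotonicity and the continuity of $I$ at $\lambda$. This convergence is uniform, by the Lipschitz bound. A limit of the chains is thus a calibrated chain of $X_\lambda$ with $y_{k+iq}=y_k$, and hence with $t_{k+iq}=t_k+ip$. Repeating this piece periodically gives a periodic calibrated chain, because $u^\lambda_{n+iq}=u^\lambda_n+ip$. This contradiction proves \eqref{eq:sep}.

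For small $\delta$, depending on $P$, the balls $B_{k+iq}$ with $0\le i<P$ are therefore disjoint. Since $\Delta_{k+iq}=\Delta_k$, the estimates \eqref{eq:L1} and \eqref{eq:ball} give
\[
\sum_{i=0}^{P-1}\eps_{k+iq}^2\le C\delta\qquad\text{for every }k,
\]
with $C$ independent of $P$. By the Cauchy--Schwarz inequality, $\bar\eps\le C\sqrt{\delta/P}$. Now \eqref{eq:lyap} yields
\[
\liminf_{n\to\infty}\frac1n\log\mu_n\ge\sqrt\delta\,\Big(c\sqrt P-\frac{C}{\sqrt P}\Big).
\]
We choose $P$ so large that the bracket is positive, and then fix $\delta$ small. The estimate holds for all $Z\in\mathcal V_\delta$, which is (c). \qed

\subsection{Proof of Proposition \ref{pr:sum}}
Fix $\lambda_1<\lambda<\lambda'<\lambda_0$, and let $Z$ be so close to $X_\lambda$ that $F_{\lambda_1}\le F_Z\le F_{\lambda'}$. Write $u_k^+=u_k^{\lambda_0}$. The value of $\mathcal L_Z^2u_k^+$ at any point is realized by an optimal two-step chain of $Z$. Its last step lies in $W$, where $F_Z\le F_{\lambda_0}-c_1$ for some fixed $c_1>0$. Hence
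\[
\mathcal L_Z^2u_k^+\le u_{k+2}^+-c_1 .
\]
Fix $y\in Y$. For $n\ge2$, consider the nondecreasing Lipschitz function $f_n(s):=\mathcal L_Z^n(u_{-n}^++s)(y)$. We have
\[
u_0^Z(y)\le f_{n+2}(0)\le f_n(-c_1)\le f_n(0)\le u_0^+(y).
\]
So there is a point of differentiability $s_n\in(-c_1,0)$ with $c_1f_n'(s_n)\le f_n(0)-f_{n+2}(0)$. Take a chain of $n$ steps realizing $f_n(s_n)$. It is optimal, it starts at time $-n\rho+O(1)$, and it ends at time $O(1)$. Varying its initial time gives a function, smooth near $s_n$, which touches $f_n$ from below at $s_n$. Its derivative there is $1/D_n$, where $D_n$ is the final gain of the chain. Therefore
\[
\sum_{n\ge2}\frac{c_1}{D_n}\le\sum_{n\ge2}\big(f_n(0)-f_{n+2}(0)\big)<\infty ,
\]
which is (d). \qed

\section{Vibrating cavities}\label{se:cav}

\subsection{Null chords and the hypotheses (A1)--(A3)}
Let $Y=\mathbb S^{d-1}$ and $X\in\mathcal C$. For $w=(t,y)$ and $w'=(t',y')$, set
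\[
G_X(w,w'):=|X(w')-X(w)|-(t'-t).
\]
This Lipschitz function increases in $t$ and decreases in $t'$, with slopes at least $1-\max|\partial_tX|$ in absolute value. We define $F_X(t,y,y')$ as its unique zero $t'$. Then (A1) holds. Since each $X(t,\cdot)$ is an embedding, $F_X-t$ is comparable to $\dist(y,y')$.

For $y\neq y'$, the points $(t,X(w))$ and $(t',X(w'))$ are joined by a null segment, which we call a \emph{chord}. Let $e\in\R^d$ be its unit velocity. The function $F_X$ is smooth there, and its differential $dt'$ is given by
\begin{equation}\label{eq:dF}
\big(1-e\cdot\partial_tX(w')\big)\,dt'=\big(1-e\cdot\partial_tX(w)\big)\,dt+e\cdot\partial_yX(w')\,dy'-e\cdot\partial_yX(w)\,dy .
\end{equation}

\begin{lemma}\label{le:chord}
Every chord lies in $Q$ except for its ends, where it is transversal to $\Sigma$.
\end{lemma}

\begin{proof}
A null segment contained in $\overline Q$ is nowhere tangent to $\Sigma$. Indeed, at a point of tangency, the restriction of $\Theta$ to the line would have a strict local minimum equal to $0$. So a chord has the stated property if and only if it is contained in $\overline Q$. The first formulation is open in $(t,y,y')$ and the second is closed, while the set $\{y\ne y'\}$ is connected. Finally, some chord is contained in $\overline Q$: take the closure of a component of the intersection of $Q$ with a null line.
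\end{proof}

Consider a two-step chain. If $y_1\in\{y_0,y_2\}$, then $t_2=F_X(t_0,y_0,y_2)$. Otherwise, by Lemma \ref{le:chord}, its two chords have different directions, since at their common end one points out of $Q$ and the other into $Q$. The strict triangle inequality gives $G_X(w_0,w_2)<0$, that is $t_2>F_X(t_0,y_0,y_2)$. Hence consecutive points $y_k$ of an optimal chain are distinct. By compactness, (A2) holds with $W=\{\dist(y,y')>c\}$.

For (A3), we take $X_\lambda=(1+\lambda)X$. Up to a dilation of spacetime, this multiplies the driving frequency by $1+\lambda$. Differentiating $G_{X_\lambda}=0$ gives $\partial_\lambda F_\lambda\ge c$ on $W$. If $G_Z(w,w')=0$, then $\dist(y,y')\le C(t'-t)$, so that
\[
|G_{X_\lambda}(w,w')|\le C\|Z-X_\lambda\|_{C^1}\,(t'-t).
\]
For $\lambda'<\lambda<\lambda''$ and $Z$ close to $X_\lambda$, this implies $G_{X_{\lambda'}}(w,w')\le0\le G_{X_{\lambda''}}(w,w')$. This is the required comparison.

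Now take a chain with $y_{k+1}\neq y_k$ which satisfies \eqref{eq:fermat}, and let $e_k$ be the velocity of its $k$-th chord. By \eqref{eq:dF}, we may define
\begin{equation}\label{eq:freq}
E_k:=\frac{\mu_k}{1-e_k\cdot\partial_tX(w_k)}=\frac{\mu_{k+1}}{1-e_k\cdot\partial_tX(w_{k+1})},\qquad \xi_k:=E_ke_k .
\end{equation}
Consider the pull-backs of $\xi_{k-1}\cdot dx-E_{k-1}dt$ and $\xi_k\cdot dx-E_kdt$ to the wall at $w_k$. Both have $dt$-component $-\mu_k$. By \eqref{eq:dF}, the equality of their $dy$-components is exactly \eqref{eq:fermat}. Together with Lemma \ref{le:chord}, this shows that the chain is a light ray, with frequencies $E_k$ comparable to $\mu_k$.

\subsection{Perturbation of periodic rays}
We shall use the deformations $X^r=X-r\phi\,\nu$, where $\phi$ is a smooth function on $(\R/\Z)\times Y$ vanishing to second order at the vertices of a periodic ray. This ray remains a ray of $X^r$, with the same frequencies. A vertex may be visited several times in a period.

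\begin{lemma}\label{le:percav}
Let $X\in\mathcal C$. If $X$ has a periodic ray with multiplier $\kappa>1$, or if $T_n(X)\in\Z$ for some $n\ge2$, then $X$ lies in the closure of $\Gexp$.
\end{lemma}

\begin{proof}
Suppose first that there is a periodic ray with $\kappa>1$, and let $\bar w_k=(\bar t_k,\bar y_k)$ be its vertices. Since $\partial_t\mathcal F=1/\kappa\neq1$, the equation $S=j$ determines $t$ as a smooth function of $\mathbf y=(y_0,\dots,y_{n-1})$ near $\bar{\mathbf y}$. So the nearby periodic chains are parametrized by $\mathbf y$. By \eqref{eq:dF}, they are rays when
\[
R_k(\mathbf y):=\Big(\frac{e_{k-1}}{1-e_{k-1}\cdot\partial_tX(w_k)}-\frac{e_k}{1-e_k\cdot\partial_tX(w_k)}\Big)\cdot\partial_yX(w_k)=0,\qquad 0\le k<n .
\]
At $\bar{\mathbf y}$, the bracket equals $b_k\nu/\mu_k$ with $b_k>0$, by \eqref{eq:jump} and \eqref{eq:freq}.

Choose a chart at each distinct vertex, and take $\phi=\frac12|y-\bar y_k|^2$ near $\bar w_k$. Replacing $X$ by $X^r$ changes the times $t_k$, the velocities $e_k$ and $\partial_tX(w_k)$ by $O(|\mathbf y-\bar{\mathbf y}|^2)$. Up to the same error, it changes $\partial_yX(w_k)$ by $-r\,\nu\otimes(y_k-\bar y_k)$. Hence the Jacobian matrix $J$ of $(R_k)$ at $\bar{\mathbf y}$ becomes
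\[
J-r\operatorname{diag}\big((b_k/\mu_k)\,\mathrm{Id}\big).
\]
This is invertible for all but finitely many $r$. For small $r\neq0$, the implicit function theorem shows that every cavity near $X^r$ has a periodic ray with multiplier close to $\kappa$. Thus $X^r\in\Gexp$.

Suppose now that $T_n(X)=j\in\Z$. By Lemma \ref{le:closed}, a maximizer of $S$ gives a periodic ray with multiplier $1$. This time we choose $\phi\ge0$ vanishing at the vertices, with positive definite Hessian in $(t,y)$ there. By the definition of $G_X$ and \eqref{eq:freq}, the first variation of $\mathcal F$ under a displacement $\delta X$ of the wall is
\[
\mu_n^{-1}\sum_{k=0}^{n-1}\xi_k\cdot\big(\delta X(w_{k+1})-\delta X(w_k)\big).
\]
At the maximizer, $\mu_n=1$ and $dS=0$. In particular, $w_n$ and $w_0+(j,0)$ agree to first order there. Summing by parts and using \eqref{eq:jump}, we find that the function $S^r$ associated with $X^r$ satisfies
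\[
S^r=S-r\sum_{k=0}^{n-1}b_k\,\phi(w_k),
\]
up to terms vanishing to third order at the maximizer. The variables $t,y_0,\dots,y_{n-1}$ all appear among the coordinates of the $w_k$. So for small $r>0$, the function $S^r$ has a nondegenerate local maximum with value $j$.

Consider \eqref{eq:per} for the cavity $(1+\lambda)X^r$, as a system for $(\lambda,t,\mathbf y)$ with parameter $a$. At $a=1$, it has the solution just found, with $\lambda=0$. The Jacobian matrix there is block triangular, with diagonal blocks $\partial_\lambda S^r>0$ and the Hessian of $S^r$. Hence there is a solution for every $a$ near $1$, and $\lambda\to0$ as $a\to1$. Taking $a<1$, we obtain cavities arbitrarily close to $X$ with a periodic ray of multiplier $1/a>1$. The first case applies to them.
\end{proof}

\section{Time-periodic metrics}\label{se:met}

\subsection{Earliest arrival times and the hypotheses (A1)--(A3)}
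Since $b_1(N)>0$, there is a smooth map $N\to\R/\Z$ which is onto on fundamental groups and has $0$ as a regular value. It lifts to a proper function $\pi$ on a connected infinite cyclic cover $\hat N$, with a deck transformation $\sigma$ such that $\pi\circ\sigma=\pi+1$. We take $Y=\pi^{-1}(0)$. Every path from $Y$ to $\sigma^2Y$ meets $\sigma Y$.

For $g\in\mathcal M$, the lifted spacetime $\R\times\hat N$ is globally hyperbolic. Let $\Phi_g(t,x,x')$ be the least $t'$ such that $(t',x')$ is in the causal future of $(t,x)$. Section \ref{se:abs} is written for maxima, so we change signs and set
\[
F_g(t,y,y'):=-\Phi_g(-t,y,\sigma y').
\]
The point $(t_k,y_k)$ of a chain thus stands for the event $(-t_k,\sigma^ky_k)$. The index $k$ still increases towards the future.

Along a spatial path $x(\cdot)$, the future null lift solves an equation $\dot t=L(t,x,\dot x)$. Here $L$ is positively homogeneous in $\dot x$, comparable to $|\dot x|$, and $|\partial_tL|\le C|\dot x|$. The function $\Phi_g$ is the minimum of the final time over all paths, and for $F_g$ only paths of bounded length compete. By Gronwall's inequality, $F_g$ is bi-Lipschitz and increasing in $t$, and continuous in $g$. Adding short arcs at the ends of a path shows that it is Lipschitz in $y,y'$. This is (A1).

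We use the following standard fact \cite[Chapter 10]{ON}. If the ends of a causal curve cannot be joined by a timelike curve, then it is an unbroken null geodesic, and none of its interior points is conjugate to either end.

Since $\sigma Y$ separates $Y$ from $\sigma^2Y$, an optimal two-step chain gives a causal curve which reaches its final position at the earliest possible time. Its ends are not timelike related, because timelike futures are open. So it is a null geodesic, and the ends of each of its two steps are not conjugate. Each step is moreover realized by a unique causal curve. Indeed, another choice would give a second unbroken geodesic, sharing an arc with the first.

For such a step, consider the map which sends an initial direction and a final time to the final position of the ray. By the absence of conjugacy, variations of the direction are mapped onto $\ker\xi$. The variation of the time gives $\dot x$, and $\xi\cdot\dot x=E>0$. So this map is a local diffeomorphism. By uniqueness and compactness, the minimizers for nearby end points and nearby metrics are close to the given one. They are therefore the rays provided by the implicit function theorem. It follows that $F_g$ is smooth near the step, with bounds which are locally uniform in $g$.

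Let $g_\lambda$ be obtained from $g$ by replacing $\alpha$ with $\alpha+\lambda$. Along a variation through rays, the homogeneity of $H$ gives $\frac{d}{dt}(\xi\cdot\delta x)=\delta H$, where $\delta H$ is the variation of the Hamiltonian. Hence, at the steps above,
\begin{equation}\label{eq:dPhi}
\partial_tF=\frac{E_{\rm initial}}{E_{\rm final}},\qquad \partial_\lambda F=\frac1{E_{\rm final}}\int|\xi|_h\,dt>0 .
\end{equation}
The steps of optimal chains form a compact set modulo integer translations. This proves (A2) and the first half of (A3). For the second half, note that the light cones of any metric near $g_\lambda$ lie between those of $g_{\lambda'}$ and $g_{\lambda''}$.

We have also shown that an optimal chain is a light ray. By \eqref{eq:dPhi}, its frequency at the $k$-th point is $\mu_k$, up to normalization. A periodic optimal chain projects to a periodic ray in $N$ with the same multiplier.

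\subsection{Perturbation of periodic rays}
The second step of the next proof is in the spirit of Klingenberg--Takens \cite{KT}.

\begin{lemma}\label{le:permet}
If $g\in\mathcal M$ has a periodic ray with multiplier $\kappa\ge1$, then there are metrics in $\Gexp$, arbitrarily close to $g$, which differ from $g$ only in the lapse.
\end{lemma}

\begin{proof}
Let $j$ be the least integer period of the ray. For $0<i<j$, the curves $x(t)$ and $x(t+i)$ have different velocities wherever they meet, by uniqueness for Hamilton's equations. So they meet only at isolated times. Hence there is a short time interval $J$ over which the ray, seen in $(\R/\Z)\times N$, has a neighbourhood met by none of its other arcs. We replace $\alpha$ by $\alpha+f$, where $f$ is supported in this neighbourhood and vanishes on the ray. This adds $f|\xi|_h$ to $H$.

\emph{Step 1: increasing the multiplier.} Choose $f$ with $\partial_xf(t,x(t))=-b(t)\,\xi(t)/|\xi(t)|_h$, where $b\ge0$ is a small nonzero bump function supported in $J$. Then $(x(t),e^{\int^tb}\xi(t))$ solves the new equations, and $\kappa$ is multiplied by $e^{\int b}$. We may therefore assume that $\kappa>1$.

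\emph{Step 2: nondegeneracy.} The ray is a fixed point of the time-$j$ map on the bundle of cotangent directions. It suffices to make this fixed point nondegenerate. It then persists, with multiplier larger than $1$, for all nearby metrics.

The linearized equations conserve $\xi\cdot\delta x$. So the linearized return map preserves the hyperplane $\{\xi\cdot\delta x=0\}$ and acts by $1/\kappa\ne1$ on the quotient. Let $R$ be its restriction to the hyperplane. We must arrange that $\det(R-\mathrm{Id})\neq0$. On the hyperplane we use the dual variables $\mathsf q=\delta x\in\ker\xi$ and $\mathsf p=\delta\xi\bmod\xi$. They solve the Jacobi equation, a linear Hamiltonian system whose $\mathsf p\mathsf p$-block $\partial_\xi^2H$ is positive definite. In particular, the instants conjugate to a given one are isolated.

Fix dual frames over $J$. A function $f$ vanishing to second order on the ray preserves the ray and its multiplier. It adds a term $-\Gamma(t)\mathsf q$ to $\dot{\mathsf p}$, and any smooth symmetric matrix $\Gamma$ with compact support in $J$ arises in this way. For the perturbation $r\Gamma$, the determinant is an entire function of $r$. It is therefore enough to find one $\Gamma$, of any size, for which it is nonzero.

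Choose $s_1<s_2$ in the interior of $J$ such that $s_2$ is conjugate neither to $s_1$ nor to $s_1+j$. Let $\Gamma$ approximate $(r_1\delta_{s_1}+r_2\delta_{s_2})\mathrm{Id}$. Up to conjugation, $R$ converges to
\[
R''\Lambda(r_2)R'\Lambda(r_1),\qquad \Lambda(r):=\begin{pmatrix}\mathrm{Id}&0\\-r\,\mathrm{Id}&\mathrm{Id}\end{pmatrix}.
\]
Here $R'$ is the propagator from $s_1$ to $s_2$, and $R''$ is the propagator from $s_2$ to $s_1+j$ followed by $\mathsf p\mapsto\mathsf p/\kappa$. Their upper right blocks $R'_{12}$ and $R''_{12}$ are invertible, by the choice of $s_2$. Set $M=R''\Lambda(r_2)R'$. Then $M_{12}=(R''R')_{12}-r_2R''_{12}R'_{12}$ is invertible for large $r_2$. Finally,
\[
\det\big(M\Lambda(r_1)-\mathrm{Id}\big)=\det\big(M-\Lambda(-r_1)\big)
\]
is a polynomial in $r_1$ with leading term $\pm\, r_1^{d-1}\det M_{12}$. It is nonzero for large $r_1$.
\end{proof}

\section{Proofs of the main theorems and their corollaries}\label{se:end}

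In both settings, we have verified (A1)--(A3) at every system $X$, with $\lambda_0$ arbitrarily small. We have also seen that an optimal chain is a light ray. Each of its steps lasts a time between $c$ and $C$, and the frequency during the $k$-th step is comparable to $\mu_k$.

\begin{proof}[Proof of Theorems \ref{th:cav} and \ref{th:met}]
Apply Proposition \ref{pr:exp}. In cases (a) and (b), Lemmas \ref{le:closed}, \ref{le:percav} and \ref{le:permet} show that $X_\lambda$ lies in the closure of $\Gexp$. In case (c), it lies in $\Gexp$. Letting $\lambda_0\to0$, we conclude that the open set $\Gexp$ is dense. For metrics, only the lapse has been modified.

A system in $\Gexp$ has a ray with $E(t)\ge c\,e^{2\chi t}$ for $t\ge0$, for some $\chi>0$. Hence $K_n\ge c\,e^{2\chi n}$, and Proposition \ref{pr:wave} with $\gamma_n=n^{-2}$ gives the statement on the energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:all}]
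Apply Proposition \ref{pr:sum}. In case (a), the system $X_\lambda$ lies in the closure of $\Gexp\subset\mathcal G$, as above. In case (d), we have $\rho\neq0$, because each step lasts a time at least $c$. Let $Z$ be near $X_\lambda$. For a large integer $l$, take the chain with $n(l)=\lceil l/|\rho|\rceil+n_0$ steps, where $n_0$ is a large fixed integer. After an integer translation in time, its ray covers a neighbourhood of $[0,l]$, with a bounded number of steps in excess. Thus $K_l\ge cD_{n(l)}$. The fibres of $l\mapsto n(l)$ have bounded size, so $\sum_l1/K_l<\infty$. Hence $X_\lambda\in\mathcal G$, and the open set $\mathcal G$ is dense.

For a system in $\mathcal G$, choose $A_n\to\infty$ with $\sum_nA_n/K_n<\infty$. Proposition \ref{pr:wave} with $\gamma_n=A_n/K_n$ gives $\En(t)\to\infty$ for a dense set of data. Moreover, $K_n/n$ is unbounded, and so is $\|U_n\|^2/n$. The Banach--Steinhaus theorem gives the last statement.
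\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
By the proof of Theorem \ref{th:met}, the metric $-c^2dt^2+|dx|^2$ belongs to $\Gexp$ for an open and dense set of functions $c$. The equation is $\square_g\psi=0$ for the conformal metric $g=c^{2/(d-1)}(-c^2dt^2+|dx|^2)$. This metric has the same Hamiltonian $H=c|\xi|$, hence the same rays and the same $K_n$. We conclude by Proposition \ref{pr:wave}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inc}]
If $s$ is the affine parameter of a light ray, then $dt/ds=g^{-1}(\zeta,dt)$ is comparable to $E$. For $g\in\Gexp$, some ray has $\int_0^\infty dt/E(t)<\infty$. It is a future inextendible null geodesic of finite affine length.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFPT} M. Berti, R. Feola, M. Procesi and S. Terracina, \emph{Reducibility of Klein--Gordon equations with maximal order perturbations}, preprint, 2024.

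\bibitem{Bir} G. D. Birkhoff, \emph{On the periodic motions of dynamical systems}, Acta Math. 50 (1927), 359--379.

\bibitem{CaR} Y. Carri\`ere and L. Rozoy, \emph{Compl\'etude des m\'etriques lorentziennes de $T^2$ et diff\'eomorphismes du cercle}, Bol. Soc. Brasil. Mat. 25 (1994), 223--235.

\bibitem{CR} F. Colombini and J. Rauch, \emph{Smooth localized parametric resonance for wave equations}, J. Reine Angew. Math. 616 (2008), 1--14.

\bibitem{Coo} J. Cooper, \emph{Asymptotic behavior for the vibrating string with a moving boundary}, J. Math. Anal. Appl. 174 (1993), 67--88.

\bibitem{CK} J. Cooper and H. Koch, \emph{The spectrum of a hyperbolic evolution operator}, J. Funct. Anal. 133 (1995), 301--328.

\bibitem{CS} J. Cooper and W. A. Strauss, \emph{Energy boundedness and decay of waves reflecting off a moving obstacle}, Indiana Univ. Math. J. 25 (1976), 671--690.

\bibitem{CDM} M. Crocce, D. A. R. Dalvit and F. D. Mazzitelli, \emph{Resonant photon creation in a three dimensional oscillating cavity}, Phys. Rev. A 64 (2001), 013808.

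\bibitem{DH} B. Davies and E. O. Hiltunen, \emph{Limit cycles govern wave energy accumulation in space-time-varying materials}, arXiv:2610.16847.

\bibitem{DDG} J. Dittrich, P. Duclos and N. Gonzalez, \emph{Stability and instability of the wave equation solutions in a pulsating domain}, Rev. Math. Phys. 10 (1998), 925--962.

\bibitem{Dod} V. V. Dodonov, \emph{Fifty years of the dynamical Casimir effect}, Physics 2 (2020), 67--104.

\bibitem{Fat} A. Fathi, \emph{Th\'eor\`eme KAM faible et th\'eorie de Mather sur les syst\`emes lagrangiens}, C. R. Acad. Sci. Paris S\'er. I 324 (1997), 1043--1046.

\bibitem{Iri} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

\bibitem{LP} R. de la Llave and N. P. Petrov, \emph{Theory of circle maps and the problem of one-dimensional optical resonator with a periodically moving wall}, Phys. Rev. E 59 (1999), 6637--6651.

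\bibitem{Mas} A. Maspero, \emph{Generic transporters for the linear time-dependent quantum harmonic oscillator on $\R$}, Int. Math. Res. Not. (2023).

\bibitem{MV} V. M\"uller and J. Vr\v{s}ovsk\'y, \emph{Orbits of linear operators tending to infinity}, Rocky Mountain J. Math. 39 (2009), 219--230.

\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian Geometry}, Academic Press, 1983.

\bibitem{PR} G. Popov and Ts. Rangelov, \emph{Exponential growth of the local energy for moving obstacles}, Osaka J. Math. 26 (1989), 881--895.

\bibitem{Ral} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in: Studies in Partial Differential Equations, MAA Stud. Math. 23 (1982), 206--248.

\bibitem{RWY} Y. Ruan, K. Wang and J. Yan, \emph{Lyapunov stability and uniqueness problems for Hamilton--Jacobi equations without monotonicity}, arXiv:2501.08556.

\bibitem{San} S. Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier 61 (2011), 145--185.

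\bibitem{Sbi} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes}, Anal. PDE 8 (2015), 1379--1420.

\bibitem{Str} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988), 19--64.

\bibitem{Suh} S. Suhr, \emph{Aubry--Mather theory for Lorentzian manifolds}, J. Fixed Point Theory Appl. 21 (2019).

\bibitem{WWY} K. Wang, L. Wang and J. Yan, \emph{Aubry--Mather theory for contact Hamiltonian systems}, Comm. Math. Phys. 366 (2019), 961--1023.

\end{thebibliography}

\end{document}
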